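\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{mainthm}{Theorem~\ref{main}}
\newtheorem*{treecor}{Corollary~\ref{trees}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbf R}
\newcommand{\HS}{\mathcal H}
\newcommand{\hs}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\hull}{hull}

\begin{document}
\title{Coarse median spaces and products of hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every geodesic coarse median space of finite rank quasiisometrically embeds in a finite product of hyperbolic spaces. No colouring, local finiteness or group action is assumed, so the theorem covers all hierarchically hyperbolic spaces and all coarse median groups of finite rank. We deduce that their asymptotic cones, and all finite-dimensional CAT(0) cube complexes, embed in finite products of real trees, and that coarse median groups of finite rank have finite asymptotic dimension.
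\end{abstract}

\maketitle

\section{Introduction}

Bowditch's coarse median spaces \cite{Bow13} are those in which every finite set resembles a subset of a CAT(0) cube complex, with an error depending on its cardinality. In rank one they are the hyperbolic spaces, and the simplest examples of higher rank are products of hyperbolic spaces.

Much has been learned about the more complicated examples by placing them inside the simple ones. Bestvina--Bromberg--Fujiwara embedded mapping class groups in finite products of hyperbolic spaces \cite[Thm~C]{BBF}. Hagen--Petyt extended this to colourable hierarchically hyperbolic groups and showed that the embedding is quasimedian \cite[Thm~3.1]{HP}, which led to Petyt's proof that these groups are quasiisometric to CAT(0) cube complexes \cite{Pet}. At the level of asymptotic cones, there are embeddings in products of $\R$--trees for mapping class groups \cite{BDS} and for finitely colourable median algebras \cite{Bow14}.

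Each of these constructions begins by sorting the domains, or the walls, into finitely many classes, one for each factor of the product. Such colourings need not exist \cite{CH,DP,Hag}. In a general coarse median space there is not even a given family of domains or walls to colour. We show that the embedding exists regardless.

\begin{mainthm}
For each $n$ there is a number $N(n)$ such that every geodesic coarse median space of rank at most $n$ quasiisometrically embeds in a product of $N(n)$ geodesic hyperbolic spaces.
\end{mainthm}

Having a coarse median of a given rank is a quasiisometry invariant, so quasigeodesic spaces are covered too. The theorem therefore applies to:
\begin{itemize}
\item all hierarchically hyperbolic spaces \cite[Thm~7.3]{BHS}, with no condition on their domains;
\item all finite-dimensional CAT(0) cube complexes, and all geodesic median spaces of finite rank;
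\item all coarse median groups of finite rank, whether or not the median is equivariant.
\end{itemize}

Rescaling turns the hyperbolic spaces into trees, which gives the following.

\begin{treecor}
Every asymptotic cone of a geodesic coarse median space of rank at most $n$, and every geodesic median space of rank at most $n$, admits a bilipschitz embedding in a product of $N(n)$ real trees. Every $n$--dimensional CAT(0) cube complex quasiisometrically embeds in a product of $N(n)$ simplicial trees.
\end{treecor}

The last statement answers a question of Davies--Petyt \cite[Question~2]{DP}. We also deduce that coarse median groups of finite rank have finite asymptotic dimension (Corollary~\ref{asdim}). This strengthens the results that they have property~A \cite{SW} and subexponential dimension growth \cite{ANWZ}.

Here is the idea of the proof. Fix a basepoint $o$. The points $u$ for which the interval $[o,u]$ has rank less than $n$ span a convex set $Z_1$. Repeating this modulo $Z_1$, and so on, cuts the space into layers. The layers are modelled on Wright's ranking of hyperplanes by corners \cite{Wri}. If $u$ lies beyond a layer, then a small movement of $u$ barely changes the part of $[o,u]$ in that layer (Lemma~\ref{layers}). This lets us string together hyperbolic spaces associated with successive layers, in the spirit of the quasitrees of metric spaces of \cite{BBF}.

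A point of a layer need not have lower rank, but it is spanned by boundedly many points that do. We therefore carry out the induction for tuples. The entries of a tuple cannot be labelled consistently, and this is where a colouring would normally be used. Instead we use a Whitney-type gluing, as in \cite{LS,Seo}, and an analogue for hyperbolic spaces of Almgren's embedding of unordered tuples (see \cite{DS}). The Whitney decompositions are taken in spaces of real parameters, so nothing needs to be assumed about the dimension or local geometry of the space itself.

Our embedding depends on $o$, and we make no claim of equivariance. It cannot always be quasimedian (Remark~\ref{notqm}). Nor can one take $N(n)=n$, even for right-angled Artin groups \cite{BBP}. The factors cannot always be trees, because a hyperbolic space can have infinite asymptotic dimension. For spaces of bounded geometry we leave this last point open.

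\begin{question}
Does every coarse median group of finite rank quasiisometrically embed in a finite product of trees?
\end{question}

\section{Background}

\subsection{Median algebras and coarse median spaces}

See \cite{BowBook,Rol} for the basic theory of median algebras. A \emph{halfspace} is a nonempty convex set whose complement is nonempty and convex. Any two disjoint convex sets are separated by a halfspace, and finitely many pairwise intersecting convex sets have a common point (the Helly property). For a subset $A$, write
\[
J(A)=\{\mu(a,a',x): a,a'\in A,\ x \text{ arbitrary}\}.
\]
In a median algebra of rank at most $n$, no $n+1$ halfspaces cross pairwise \cite[Prop.~6.2]{Bow13}, and the convex hull of $A$ is $J^n(A)$ \cite[Prop.~8.2.3]{BowBook}.

\begin{definition}[Coarse median space]
A metric space $(X,d)$ with a map $\mu:X^3\to X$ is a \emph{coarse median space of rank at most $n$} if $\mu$ is coarsely Lipschitz and there is a function $\kappa$ with the following property. For each finite $A\subset X$ there are a finite median algebra $\Pi$ of rank at most $n$ and maps $\pi:A\to\Pi$ and $\lambda:\Pi\to X$ such that $\lambda$ preserves medians, and $\lambda\pi$ is the identity, up to error $\kappa(|A|)$.
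\end{definition}

Until Section~\ref{applications}, we fix a geodesic coarse median space $X$ of rank at most $n\ge1$ and a basepoint $o$. After a bounded perturbation, $\mu$ is symmetric and $\mu(x,x,y)=x$. Write $x\wedge y=\mu(o,x,y)$ and $A\wedge B=\{a\wedge b:a\in A,\ b\in B\}$.

Set $\hull(A)=J^n(A\cup\{o\})$. We call a subset of $X$ \emph{convex} if it has this form. For convex $Z$ and finite $A,B\subset X$, define
\begin{align*}
e_Z(A,B)&=\sup_{a\in A}d\big(a,\hull(Z\cup B)\big), \qquad |A|_Z=e_Z(A,\varnothing),\\
D_Z(A,B)&=d_{Haus}\big(\hull(Z\cup A),\hull(Z\cup B)\big).
\end{align*}
Then $D_Z$ is a pseudometric, which one should think of as distance modulo $Z$. Points and tuples are treated as finite sets in these expressions.

A \emph{constant} may depend on $X$ and on the numbers $m$ and $R$ introduced below, but never on a choice of points, of a convex set, or of a layer. We write $s\lesssim t$ if $s\le C(t+1)$ for a constant $C$, and $O(1)$ for a quantity whose absolute value is bounded by a constant.

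\subsection{Limits}

Fix a nonprincipal ultrafilter $\omega$. Given scales $s_i\to\infty$, call a sequence $(t_i)$ \emph{negligible} if $\lim_\omega t_i/s_i=0$. The corresponding \emph{limit} $M$ is the set of all sequences in $X$, with two sequences identified when their distance is negligible.

The map $\mu$ makes $M$ a median algebra of rank at most $n$. Indeed, as in \cite[Thm~2.3]{Bow13}, every finite subset of $M$ lies in a homomorphic image of a finite median algebra of rank at most $n$. The points at finite rescaled distance from a given point of $M$ form an asymptotic cone of $X$. Each such cone has a bilipschitz equivalent median metric inducing the same median \cite[Thm~6.9]{Bow18}.

A sequence of subsets $A_i\subset X$ defines a subset of $M$, which we denote by $A$. The limit of $\hull(A_i)$ is the convex hull of $A\cup\{o\}$. Let $\HS(A)$ be the set of halfspaces of $M$ that meet $A$ and do not contain $o$, and put $\HS_Z(A)=\HS(A)\smallsetminus\HS(Z)$. Then
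\[
\HS(\hull A)=\HS(A),\qquad \HS(A\wedge B)=\HS(A)\cap\HS(B).
\]
Since halfspaces separate points from convex sets, we have the following dictionary.
\begin{align*}
e_Z(A,B)\text{ is negligible}&\iff\HS_Z(A)\subset\HS_Z(B);\\
D_Z(A,B)\text{ is negligible}&\iff\HS_Z(A)=\HS_Z(B).
\end{align*}

\begin{lemma}[Limit criterion]\label{criterion}
Let $s$ and $t$ be nonnegative functions on some family of configurations in $X$. Suppose that, for every sequence of configurations and every limit, $s$ is negligible whenever $t$ is. Then $s\lesssim t$.
\end{lemma}

\begin{proof}
Otherwise there are configurations with $s\ge i(t+1)$. Use the scales $i(t+1)$.
\end{proof}

Thus inclusions between sets of halfspaces yield linear inequalities in $X$. We use this constantly, usually recording only the relevant inclusion. For example, $D_Z(A,B)$ is comparable to $e_Z(A,B)+e_Z(B,A)$, the number $|x|_Z$ is comparable to $d(x,Z)$, and $D_{\{o\}}(x,y)$ is comparable to $d(x,y)$.

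\subsection{Gates and breadth}

\begin{lemma}[Gates]\label{gates}
For each convex $Z$ and each $x\in X$ there is a point $g\in Z$ with $d(g,\mu(x,g,z))\lesssim1$ for all $z\in Z$. In every limit, $\HS(g)=\HS(x)\cap\HS(Z)$.
\end{lemma}

We fix such a point $g$ and call it the \emph{gate} of $x$ in $Z$.

\begin{proof}
For $z\in Z$, let $\theta(z)=\sup_{z'\in Z}d(z,\mu(x,z,z'))$. This is finite because $\mu$ is coarsely Lipschitz. Suppose that $s_i=\inf_{Z_i}\theta\to\infty$ for some sequence $(Z_i,x_i)$. Choose $z_i\in Z_i$ with $\theta(z_i)\le s_i+1$ and pass to the limit at scales $s_i$.

Each $b$ in $B=Z\cap[x,z]$ equals $\mu(x,z,b)$, so $B$ lies in the unit ball about $z$. Let $d'$ be a median metric on the cone based at $z$, and choose $b\in B$ with $d'(z,b)$ within $\eps$ of the supremum. For $z'\in Z$, the point $b'=\mu(x,b,z')$ lies in $B$ and $b\in[z,b']$, so $d'(b,b')\le\eps$. For small $\eps$ this gives $\lim_\omega\theta(b_i)/s_i\le\frac12$, a contradiction.

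In a limit, $g\in Z$ and $g\in[x,z]$ for all $z\in Z$, including $z=o$. The formula for $\HS(g)$ follows.
\end{proof}

For $k\ge1$, the \emph{$k$--breadth} of $u$ modulo $Z$ is
\[
b_k(u;Z)=\sup_{x_1,\dots,x_k\in X}\ \min_i\ e_Z\big(u\wedge x_i,\{u\wedge x_j:j\ne i\}\big).
\]

\begin{lemma}\label{breadth}
In any limit, $b_k(u;Z)$ is non-negligible if and only if $\HS_Z(u)$ contains $k$ pairwise non-nested halfspaces. Consequently $b_{n+1}(u;Z)\lesssim1$ and $|u|_Z\lesssim b_1(u;Z)$. Moreover, if $Z\subset Y$ are convex then
\begin{equation}\label{mono}
b_k(u';Y)\lesssim b_k(u;Z)+e_Z(u',u).
\end{equation}
\end{lemma}

\begin{proof}
If the breadth is non-negligible, then there are points $x_i$ and halfspaces $\hs_i\in\HS_Z(u)$ such that $u\wedge x_j\in\hs_i$ exactly when $j=i$. These are pairwise non-nested. Conversely, given pairwise non-nested $\hs_i\in\HS_Z(u)$, the Helly property provides $x_i\in\hs_i\smallsetminus\bigcup_{j\ne i}\hs_j$, and these points witness the breadth. Non-nested elements of $\HS(u)$ cross, so the inequalities follow from Lemma~\ref{criterion}.
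\end{proof}

Let
\[
S_k(Z,R)=\{u\in X:b_{k+1}(u;Z)\le R\}.
\]
This is the set of points that have rank at most $k$ modulo $Z$ at scale $R$. We always take $R$ large enough that it contains $Z$. By \eqref{mono}, there is a constant $R^+\ge R$ such that $u\wedge x\in S_k(Z,R^+)$ whenever $u\in S_k(Z,R)$ and $x\in X$.

\subsection{Gromov products}

We describe maps to hyperbolic spaces by their Gromov products.

\begin{definition}[Form]
A \emph{form} on a set $W$ is a symmetric function $\beta:W\times W\to[0,\infty)$ such that $\beta(x,y)\le\beta(x,x)$ and, for a constant $C$,
\begin{equation}\label{F}
\beta(x,z)\ge\min\{\beta(x,y),\beta(y,z)\}-C. \tag{F}
\end{equation}
If $W$ has a pseudometric $D$, then $\beta$ is \emph{Lipschitz} if also
\begin{equation}\label{L}
\beta(x,y)\ge\beta(x,x)-CD(x,y)-C. \tag{L}
\end{equation}
Write $d_\beta(x,y)=\beta(x,x)+\beta(y,y)-2\beta(x,y)$. A finite family of Lipschitz forms \emph{separates} $W$ if $D(x,y)\lesssim\max_\beta d_\beta(x,y)$.
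\end{definition}

A nonnegative symmetric function satisfying \eqref{F} becomes a form after a bounded change: replace $\beta(x,y)$ by $\min\{\beta(x,y),\beta(x,x),\beta(y,y)\}$.

Adding $2C+1$ to $d_\beta$ off the diagonal gives a metric $\bar d_\beta$, which satisfies Gromov's four-point condition by \eqref{F}. Every such metric space embeds isometrically in a geodesic hyperbolic space \cite[Thm~4.1]{BS}. If $\beta$ is Lipschitz then $d_\beta\lesssim D$. Hence a space separated by $N$ forms quasiisometrically embeds in a product of $N$ geodesic hyperbolic spaces.

\section{The embedding}

\begin{theorem}\label{main}
For each $n$ there is a number $N(n)$ such that every geodesic coarse median space of rank at most $n$ quasiisometrically embeds in a product of $N(n)$ geodesic hyperbolic spaces.
\end{theorem}

For the induction, we need our forms to be large only on tuples that have something in common. A form on a set of tuples is \emph{dominated} modulo $Z$ if
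\[
\beta(A,B)\le f(|A\wedge B|_Z)
\]
for a nondecreasing function $f$. We count $f$ among the constants.

\begin{proposition}\label{induction}
Let $0\le k\le n$ and $m\ge1$, and let $R$ be given. For every convex $Z$, the pseudometric space $(S_k(Z,R)^m,D_Z)$ is separated by a family of dominated Lipschitz forms. The number of forms is bounded in terms of $n$, $k$ and $m$, and the constants do not depend on $Z$.
\end{proposition}

Theorem~\ref{main} is the case $Z=\{o\}$, $k=n$, $m=1$, because $S_n(\{o\},R)=X$ for large $R$.

We prove the proposition by induction on $k$ and then on $m$, for all $R$ and $Z$ at once. When $k=0$ the space is bounded, by Lemma~\ref{breadth}, so the zero form will do. After two preparatory subsections, the case $m=1$ is treated in Section~\ref{single} and the case $m\ge2$ in Section~\ref{tuples}.

\subsection{Operations on forms}

Here $(W,D)$ is any pseudometric space, and the constants in each conclusion depend only on those in the hypotheses. We write $t_+=\max\{t,0\}$. The first lemma is a version of McShane's extension formula.

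\begin{lemma}[Extension]\label{extension}
Let $\beta$ be a Lipschitz form on a nonempty subset $V\subset W$, with constant $C$, and let $K\ge2C$. Put $\psi_x(p)=\beta(p,p)-KD(x,p)$. Then
\[
\hat\beta(x,y)=\sup_{p,q\in V}\min\{\beta(p,q),\psi_x(p),\psi_y(q)\}_+
\]
is a Lipschitz form on $W$ that agrees with $\beta$ on $V$ up to bounded error.
\end{lemma}

\begin{proof}
By \eqref{L}, we have $\psi_x(p)\le\beta(q,q)+CD(x,q)+C$ for all $q\in V$, so the supremum is finite. Averaging \eqref{L} for $(p,q)$ and $(q,p)$ gives
\[
\beta(p,q)\ge\min\{\psi_x(p),\psi_x(q)\}-C\qquad\text{for all } x\in W.
\]
This and two applications of \eqref{F} for $\beta$ give \eqref{F} for $\hat\beta$. We have $\hat\beta(x,x)=\sup_p\psi_x(p)_+$, and taking $q=p$ in the definition gives \eqref{L}.

If $x,y\in V$, then $\hat\beta(x,y)\ge\beta(x,y)$. The two inequalities above also give $\beta(x,p)\ge\psi_x(p)-2C$, so $\beta(x,y)\ge\hat\beta(x,y)-O(1)$ by \eqref{F}.
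\end{proof}

\begin{lemma}[Localisation]\label{localise}
Let $w:W\to[0,\infty)$ be $1$--Lipschitz. Let $\beta$ be a form on $\Omega=\{w>0\}$ that satisfies \eqref{L} whenever $D(x,y)\le w(x)$. Then there are $18$ Lipschitz forms $\beta'$ on $W$, at most $\beta$ on $\Omega\times\Omega$ and zero elsewhere, such that for $x\in\Omega$ and $y\in W$,
\[
32\max_{\beta'}d_{\beta'}(x,y)\ge
\begin{cases}
\min\{w(x),d_\beta(x,y)\}&\text{if }\frac18w(x)\le w(y)\le8w(x),\\
\min\{w(x),\beta(x,x)\}&\text{otherwise.}
\end{cases}
\]
\end{lemma}

\begin{proof}
Write $h(x)=\beta(x,x)$. For integers $i$ and $l\ge0$, put $r=2^i$ and $a=lr$, and define on $\Omega$
\[
\phi_{i,l}=\min\{h-a,\ 2(a+3r-h),\ 2(w-r),\ 2(33r-w)\}_+.
\]
Call $\{\phi_{i,l}>0\}$ a \emph{piece}. Note that $\phi_{i,l}=h-a$ wherever $2r\le w\le32r$ and $a\le h\le a+2r$.

Colour the pieces by $(i\bmod6,\ l\bmod3)$. Pieces of the same colour are disjoint. For each colour, set
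\[
\beta'(x,y)=\min\{\phi_{i,l}(x),\phi_{i,l}(y),\beta(x,y)-a\}_+
\]
if $x$ and $y$ lie in a common piece of that colour, and $\beta'(x,y)=0$ otherwise. This is a form.

To check \eqref{L}, suppose that $x$ lies in a piece. If $D(x,y)\ge r/2$, it suffices that $\phi_{i,l}\le3r$. Otherwise $D(x,y)\le\min\{w(x),w(y)\}$. Then $h(y)$ and $\beta(x,y)$ differ from $h(x)$ by an amount $\lesssim D(x,y)$, and \eqref{L} follows.

Now suppose that $w(x)$ and $w(y)$ are within a factor of $8$. Choose $r$ so that the smaller lies in $[2r,4r)$, and assume by symmetry that $h(x)\ge h(y)$. Choose $a$ with $r\le h(x)-a<2r$, or $a=0$ if $h(x)<r$. If $\beta(x,y)\ge a$, then $d_{\beta'}(x,y)\ge d_\beta(x,y)$. Otherwise $a>0$ and $\beta'(x,y)=0$, so $d_{\beta'}(x,y)\ge r$.

In the remaining case, we can choose $r$ with $w(x)\in[2r,32r]$ and $w(y)\notin(r,33r)$. With $a$ as before, $d_{\beta'}(x,y)\ge h(x)-a\ge\min\{r,h(x)\}$.
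\end{proof}

\begin{lemma}[Unordered tuples]\label{sym}
Let $\beta$ be a form on a set $Y$, and give $Y^m$ the pseudometric
\[
\Delta_\beta(P,Q)=\min_{\pi\in\mathrm{Sym}(m)}\max_i\ \bar d_\beta(p_i,q_{\pi(i)}).
\]
Then $Y^m$ is separated by at most $18m^2$ Lipschitz forms $\beta'$, each satisfying $\beta'(P,Q)\le\max_{i,j}\beta(p_i,q_j)$.
\end{lemma}

\begin{proof}
Order each tuple so that the \emph{heights} $t_i(P)=\beta(p_i,p_i)$ are nonincreasing, and set $t_0=\infty$ and $t_{m+1}=-\infty$. The functions $t_1,\dots,t_m$ are $1$--Lipschitz. For an interval of indices $I=[i,j]$, let
\[
w_I=\tfrac14\min\{t_{i-1}-t_i,\ t_j-t_{j+1}\},\qquad
\beta_I(P,Q)=\max_{\pi\in\mathrm{Sym}(I)}\min_{l\in I}\beta(p_l,q_{\pi(l)}).
\]
Then $\beta_I$ is a form on $\{w_I>0\}$, with $\beta_I(P,P)=t_j(P)$. If $\Delta_\beta(P,Q)\le w_I(P)$, then an optimal matching preserves $I$, so \eqref{L} holds. Apply Lemma~\ref{localise} to each $\beta_I$, except when $I=[1,m]$, in which case $\beta_I$ is already a Lipschitz form on $Y^m$.

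Let $\Delta=\Delta_\beta(P,Q)$ be large, and let $\rho=\Delta/20m$. Divide the $2m$ heights of $P$ and $Q$ into clusters by cutting at every gap longer than $\rho$. Each cluster has diameter at most $\Delta/10$. If $I$ is the set of indices that $P$ has in one cluster, then $w_I(P)\ge\rho/4$. By Lemma~\ref{localise}, it suffices to find such an $I=[i,j]$, possibly after exchanging $P$ and $Q$, for which
\[
t_j(P)\ge\rho,\qquad\text{and}\qquad t_j(P)-\beta_I(P,Q)\ge\rho\ \text{ if }w_I(Q)>0.
\]

Suppose that some cluster contains different numbers of entries of $P$ and $Q$. Take the highest such cluster, and say that $P$ has more entries there. Then $0\le t_j(Q)<t_j(P)-\rho$, so this cluster works.

Otherwise $P$ and $Q$ have the same indices in every cluster. If $\beta_I(P,Q)\ge t_j(P)-\Delta/4$ for all clusters, then the corresponding matchings give $\Delta\le\frac7{10}\Delta+O(1)$. This is false for large $\Delta$, so again some cluster works.
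\end{proof}

\begin{corollary}[Sparse families]\label{sparse}
Let $(\beta_j)$ be a family of Lipschitz forms on $W$ with uniform constants. Suppose that, for each $x$, at most $m$ of the numbers $\beta_j(x,x)$ are nonzero. Then there are at most $18m^2$ Lipschitz forms $\beta'\le\sup_j\beta_j$ with $\sup_jd_{\beta_j}\lesssim\max_{\beta'}d_{\beta'}$.
\end{corollary}

\begin{proof}
Let $Y$ consist of a point $*$ and one copy of $W$ for each $j$. Give it the form $\beta$ that equals $\beta_j$ on the $j^{\mathrm{th}}$ copy and vanishes on all other pairs. Send $x\in W$ to the tuple of those copies of $x$ that have nonzero height, padded with $*$. The $\Delta_\beta$--distance between the images of $x$ and $y$ is comparable to $\sup_jd_{\beta_j}(x,y)$. Apply Lemma~\ref{sym}.
\end{proof}

\subsection{Layers}

\begin{lemma}[Layers]\label{layers}
Let $k\ge1$ and $S=S_k(Z,R)$. There are a constant $R'$ and convex sets $Z=Z_0\subset Z_1\subset\cdots$ exhausting $X$ with the following properties. Write
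\[
\ell(x)=\min\{j\ge0:x\in Z_j\},\qquad\ip xy=\ell(x\wedge y),\qquad Z_j=Z\ \text{ for }j<0.
\]
\begin{enumerate}
\item We have $\ell(x)-\ell(y)\lesssim e_Z(x,y)$ and $\ip xy\le\ell(x)+1$.
\item For each $x\in X$ and $j\ge0$ there is a tuple $x^j\in S_{k-1}(Z_j,R')^{2^n}$ such that $\HS(x^j)=\HS(x)\cap\HS(Z_{j+1})$ in every limit.
\item If $u\in S$, $x\in X$ and $p=\ip ux$, then in every limit
\[
\HS_Z(u)\cap\HS(Z_{p-2})\ \subset\ \HS(u)\cap\HS(x)\ \subset\ \HS(Z_p).
\]
\item If $v\in S$, then $\ip xy\ge\min\{\ip xv,\ip vy\}-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first claim that there is a constant $C_1$ such that, if $u\in S$ has gate $g$ in a convex set $Y\supset Z$, then
\begin{equation}\label{freeze}
b_k(u\wedge x;Y)>C_1\implies e_Z(g,x)\le C_1.
\end{equation}
If not, there is a limit in which neither quantity is negligible. Then there are pairwise non-nested $\hs_1,\dots,\hs_k\in\HS_Y(u)\cap\HS(x)$, and there is $\hs\in\HS_Z(u)\cap\HS(Y)$ that does not contain $x$. We have $\hs\not\subset\hs_i$ because $\hs$ meets $Y$, and $\hs_i\not\subset\hs$ because $x\in\hs_i$. This gives $k+1$ pairwise non-nested elements of $\HS_Z(u)$, whereas $b_{k+1}(u;Z)\le R$ is negligible. The claim follows.

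Let $L\ge1$ be a large constant, specified below. By \eqref{mono}, there is $R_1\ge C_1$ such that $S_{k-1}(Y,R_1)$ contains the $L$--neighbourhood of $Y$ for every convex $Y$. Define
\[
Z_{j+1}=\hull S_{k-1}(Z_j,R_1).
\]
Since $X$ is geodesic, these sets exhaust it.

(1) We have $d(x,Z_{\ell(y)})\lesssim e_Z(x,y)$, which gives the first statement. Also, $d(x\wedge y,Z_{\ell(x)})$ is bounded independently of $L$, and we take $L$ larger than this bound.

(2) The gate $g$ of $x$ in $Z_{j+1}$ lies in the hull of a $2^n$--tuple $F$ of points of $S_{k-1}(Z_j,R_1)$, by the definition of $J^n$. Let $x^j=x\wedge F$. Its entries lie in $S_{k-1}(Z_j,R')$ for $R'=R_1^+$. In a limit,
\[
\HS(x^j)\subset\HS(x)\cap\HS(Z_{j+1})=\HS(g)\subset\HS(x)\cap\HS(F)=\HS(x^j).
\]

(3) The second inclusion holds because $u\wedge x\in Z_p$. The first is vacuous if $p<2$. Otherwise $u\wedge x\notin Z_{p-1}$, so $b_k(u\wedge x;Z_{p-2})>C_1$ and \eqref{freeze} applies.

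(4) Suppose that $\ip xv,\ip vy\ge j+3$ with $j\ge0$. By (1), $v\notin Z_{j+1}$, so $d(v,Z_j)>L$. As $t$ runs along a geodesic from $o$ to $v$, the point $v\wedge t$ moves from $o$ to $v$ with bounded jumps. So there is a point $v'=v\wedge t$ with $L-O(1)\le d(v',Z_j)\le L$. In particular $v'\in Z_{j+1}$.

Let $g$ be the gate of $v$ in $Z_{j+1}$. By \eqref{freeze}, both $e_Z(g,x)$ and $e_Z(g,y)$ are at most $C_1$. Hence $\HS_Z(v')\subset\HS_Z(g)\subset\HS(x\wedge y)$ in any limit, and so $d(v',Z_j)\lesssim d(x\wedge y,Z_j)$. This deduction is valid for arbitrary convex sets in place of $Z_j$ and $Z_{j+1}$, so its constant does not depend on $L$. For large $L$ we conclude that $x\wedge y\notin Z_j$, that is, $\ip xy\ge j+1$.
\end{proof}

\subsection{The proof of Proposition~\ref{induction} for single points}\label{single}

Let $k\ge1$ and $m=1$. Write $S=S_k(Z,R)$ and $S^+=S_k(Z,R^+)$, and apply Lemma~\ref{layers} to $S^+$. For $u,v\in S^+$, put $D_j(u,v)=D_{Z_j}(u^j,v^j)$.

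By induction, each space $S_{k-1}(Z_j,R')^{2^n}$ is separated by forms $\gamma_{j,1},\dots,\gamma_{j,N}$ that are dominated modulo $Z_j$, with $N$ and the constants independent of $j$. Fix an index $t\le N$ and write
\[
\beta_j(u,v)=\gamma_{j,t}(u^j,v^j),\qquad h_j(u)=\beta_j(u,u).
\]
Parts (2) and (3) of Lemma~\ref{layers} give the following.
\begin{itemize}
\item[(a)] $D_j(u,v)\lesssim D_Z(u,v)$.
\item[(b)] If $j\le\ip uv-3$, then $D_j(u,v)\lesssim1$. Hence $\beta_j(u,v)$, $h_j(u)$ and $h_j(v)$ differ by at most a constant $c$.
\item[(c)] $|u^j\wedge v^j|_{Z_j}\lesssim d(u\wedge v,Z_j)$. Hence $\beta_j(u,v)\lesssim1$ if $j\ge\ip uv$.
\end{itemize}
We would like to add the $\beta_j$ together, but the errors in (b) would accumulate. We first make them summable.

\begin{lemma}\label{smooth}
There are functions $\lambda_j:S^+\to[0,\infty)$ with $h_j-c\le\lambda_j\le h_j$ such that
\[
|\lambda_j(u)-\lambda_j(v)|\le24c\cdot2^{(j-\ip uv)/2}\qquad\text{whenever }j\le\ip uv-3.
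\]
\end{lemma}

\begin{proof}
Consider chains $u=u_0,\dots,u_p$ in $S^+$, with $p\ge0$, such that $\ip{u_{i-1}}{u_i}\ge j+3$ for all $i$. The \emph{cost} of a chain is $\sum_i2^{(j-\ip{u_{i-1}}{u_i})/2}$. Let $\lambda_j(u)$ be the infimum of $h_j(u_p)+24c\cdot\mathrm{cost}$ over all such chains. Only the lower bound on $\lambda_j$ needs proof.

The function $q(u,v)=2^{-\ip uv/2}$ satisfies $q(u,w)\le2\max\{q(u,v),q(v,w)\}$, by Lemma~\ref{layers}(4). Frink's chain inequality \cite{Fri} therefore gives $q(u_0,u_p)\le4\sum q(u_{i-1},u_i)$ for $p\ge1$. So a chain of cost at most $\frac1{12}$ with $p\ge1$ has $\ip{u_0}{u_p}\ge j+3$, and it changes $h_j$ by at most $c$.

Cut an arbitrary chain into consecutive blocks, ending a block as soon as its cost exceeds $\frac1{12}$. Each complete block changes $h_j$ by at most $2c$, and there are at most $12\cdot\mathrm{cost}$ of them. What remains changes $h_j$ by at most $c$.
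\end{proof}

Fix a residue class modulo $4$. All sums below are over nonnegative $j$ in this class, unless stated otherwise. For $u,v\in S^+$ and $p=\ip uv$, define
\[
\beta(u,v)=p+\sum_{j\le p-3}\min\{\lambda_j(u),\lambda_j(v)\}+\sum_{p-2\le j<p}\beta_j(u,v).
\]
By (b) and (c), the contribution of any one index $j$ is $\beta_j(u,v)+O(1)$, whichever range it lies in. We verify the required properties in turn.

\medskip\noindent\emph{Inequality \eqref{F}.}
Let $p=\ip uv\le\ip vw$, so that $\ip uw\ge p-2$. Let $l$ be the member of the residue class in $[p-4,p-1]$, with $\beta_l=0$ if $l<0$. Put $\Lambda=p+\sum_{j<l}\lambda_j(v)$. The indices in this sum are at most $p-5$, so Lemma~\ref{smooth} gives
\[
\beta(u,v)=\Lambda+\beta_l(u,v)+O(1),\qquad\beta(u,w)\ge\Lambda+\beta_l(u,w)-O(1).
\]
If $\ip vw\ge l+3$, then $\beta_l(v,w)\ge\beta_l(u,v)-O(1)$ by (b). Hence $\beta_l(u,w)\ge\beta_l(u,v)-O(1)$, and so $\beta(u,w)\ge\beta(u,v)-O(1)$. Otherwise $\beta(v,w)=\Lambda+\beta_l(v,w)+O(1)$, and \eqref{F} follows from \eqref{F} for $\beta_l$. Thus $\beta$ is a form on $S^+$, after a bounded change.

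\medskip\noindent\emph{Inequality \eqref{L}.}
Suppose first that $u,v\in S^+$ are at bounded $D_Z$--distance. Then $\ip uv=\ell(u)+O(1)$ by Lemma~\ref{layers}(1). Apart from a geometric series, $\beta(u,u)$ and $\beta(u,v)$ differ in boundedly many terms. By (a), each of these differences is bounded. So $\beta(u,v)\ge\beta(u,u)-O(1)$.

Now let $u,v\in S$ be arbitrary, and let $g$ be the gate of $u$ in $\hull(Z\cup\{v\})$. We have $d(u,g)\lesssim D_Z(u,v)$ and $D_Z(u\wedge g,u\wedge v)\lesssim1$. The points $u\wedge x$, for $x$ on a geodesic from $u$ to $g$, lie in $S^+$. Doing the same from $v$, we join $u$ to $v$ in $S^+$ by a chain of bounded steps, the number of steps being $\lesssim D_Z(u,v)$. Applying \eqref{F} along this chain proves \eqref{L} on $S$.

\medskip\noindent\emph{Domination.}
We have $\ip uv\lesssim|u\wedge v|_Z$ by Lemma~\ref{layers}(1), and this bounds the number of terms in $\beta(u,v)$. Each term is bounded in terms of $|u\wedge v|_Z$, by (c) and the domination of $\gamma_{j,t}$.

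\medskip\noindent\emph{Separation.}
Let $p=\ip uv$ and $j_0=(p-2)_+$. For $j<j_0$, the $j^{\mathrm{th}}$ term of $\beta(u,u)$ is at least that of $\beta(u,v)$. For $j_0\le j<\ell(u)$, the $j^{\mathrm{th}}$ term of $\beta(u,u)$ is at least $(h_j(u)-c)_+$, and $\beta(u,v)$ has at most one term with $j\ge j_0$. The summand $\ell(u)-p$ absorbs one constant for each layer, so
\[
\ell(u)-p+\sum_{j_0\le j<\ell(u)}\big(h_j(u)-\beta_j(u,v)\big)\lesssim\beta(u,u)-\beta(u,v).
\]
The same holds with $u$ and $v$ exchanged, and $h_j(v)\lesssim1$ for $j\ge\ell(v)$. Now sum over the four residue classes and all $t$, and use the fact that the $\gamma_{j,t}$ separate. With the sum now over all integers in the range, we obtain
\begin{equation}\label{sumlayers}
\sum_{j_0\le j<\ell(u)}\big(1+D_j(u,v)\big)\lesssim\max_\beta d_\beta(u,v).
\end{equation}

Let $g_j$ be the gate of $u$ in $Z_j$, and let $A_j=\{v,g_j\}$. In any limit, $\HS(A_j)\subset\HS(A_{j+1})$, and the difference is contained in $\HS_{Z_j}(u^j)\smallsetminus\HS(v^j)$. Therefore $D_Z(A_j,A_{j+1})\lesssim D_j(u,v)$. Moreover $D_Z(v,A_{j_0})\lesssim1$ by Lemma~\ref{layers}(3), and $e_Z(u,A_{\ell(u)})\lesssim1$.

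By the triangle inequality for $D_Z$ and \eqref{sumlayers}, we get $e_Z(u,v)\lesssim\max_\beta d_\beta(u,v)$. The same holds for $e_Z(v,u)$. So the $4N$ forms $\beta$ separate $S$, which proves the case $m=1$.

\subsection{The proof of Proposition~\ref{induction} for tuples}\label{tuples}

Let $k\ge1$ and $m\ge2$. Write $S=S_k(Z,R)$ and $W=S^m$, and this time apply Lemma~\ref{layers} to $S$. Entries of a tuple are distinguished by their position, and $A\smallsetminus u$ denotes $A$ with the entry $u$ deleted. Let $\mathbf o=(o,\dots,o)$.

Regard $S^{m-1}$ as a subset of $W$ by appending $o$, and let $r(A)$ be the $D_Z$--distance from $A$ to $S^{m-1}$. For every entry $u$ of $A$ we have
\begin{equation}\label{private}
r(A)\lesssim e_Z(u,A\smallsetminus u).
\end{equation}
We construct one family of forms for pairs that are close to $S^{m-1}$, and another for the remaining pairs.

\begin{lemma}\label{near}
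There are a constant $\delta>0$ and boundedly many dominated Lipschitz forms $\hat\beta$ on $W$ such that $D_Z(A,B)\lesssim\max d_{\hat\beta}(A,B)$ whenever $r(A),r(B)\le\delta D_Z(A,B)$.
\end{lemma}

\begin{proof}
By induction on $m$, the space $S_k(Z,R^+)^{m-1}$ is separated by dominated forms $\beta$. Restrict them to $S^{m-1}$ and extend them to $W$ by Lemma~\ref{extension}, with $K$ large. The extensions are Lipschitz and still separate $S^{m-1}$, so the inequality holds for small $\delta$.

To prove domination, let $A,B\in W$ and $P,Q\in S^{m-1}$, and put
\[
\tau=\min\{\beta(P,Q),\psi_A(P),\psi_B(Q)\}.
\]
Form $P'$ by replacing each entry $p$ of $P$ by $p\wedge g$, where $g$ is the gate of $p$ in $\hull(Z\cup A)$. The entries of $P'$ lie in $S_k(Z,R^+)$, and $\HS_Z(P')=\HS_Z(P)\cap\HS(A)$ in any limit. Thus $D_Z(P,P')\lesssim D_Z(A,P)$. If $K$ is large enough, then \eqref{L} gives $\beta(P,P')\ge\tau-O(1)$.

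Define $Q'$ similarly from $Q$ and $B$. Then $\tau\le\beta(P',Q')+O(1)$ and $|P'\wedge Q'|_Z\lesssim|A\wedge B|_Z$. Since $\beta$ is dominated, so is $\hat\beta$.
\end{proof}

For an entry $u$ of $A$, let
\[
a(u)=\max\{\ip u{u'}:u'\in A\smallsetminus u\}.
\]
This is the layer in which $u$ leaves the other entries. Call an entry $u'$ attaining the maximum a \emph{partner} of $u$, and note that $a(u')\ge a(u)$. Let $T(A)$ be the set of numbers $a(u)$. The next lemma shows that this set is stable away from $S^{m-1}$.

\begin{lemma}[Matching]\label{matching}
There are constants $\eps\in(0,\frac12)$ and $r_0$ such that, if $r(A)\ge r_0$ and $D_Z(A,B)\le\eps r(A)$, then there are bijections $\sigma:A\to B$ and $\sigma':B\to A$ with
\[
\ip u{\sigma u}\ge a(u)-2,\qquad\ip v{\sigma'v}\ge a(v)-2
\]
for all entries. Moreover, $T(A)$ and $T(B)$ are at Hausdorff distance at most $6$.
\end{lemma}

\begin{proof}
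Write $D=D_Z(A,B)$. For $u\in A$, let $v^*\in B$ maximise $\ip u{v^*}$.

Suppose that $\ip u{v^*}\le a(u)-2$. By Lemma~\ref{layers}(3), in any limit $\HS_Z(u)\cap\HS(B)$ is contained in $\HS(Z_{a(u)-2})$, and hence in $\HS(u')$ for a partner $u'$. Thus $e_Z(u,A\smallsetminus u)\lesssim D$. This contradicts \eqref{private} if $\eps$ is small and $r_0$ is large. So $\ip u{v^*}\ge a(u)-1$.

Let $N(u)=\{v\in B:\ip uv\ge a(u)-2\}$, which contains $v^*$. If $v\notin N(u)$, then $\ip uv\le\ip u{v^*}-2$, so $\HS_Z(u)\cap\HS(v)\subset\HS(v^*)$. Therefore $e_Z(u,N(u))\lesssim D$.

Suppose that some set $U$ of entries of $A$ has $|\bigcup_{u\in U}N(u)|<|U|$. Replacing $U$ by this union gives a shorter tuple whose distance from $A$ is $\lesssim D$. Hence $r(A)\lesssim D$, which is again impossible. Hall's marriage theorem now provides $\sigma$. Since $r(B)\ge r(A)/2$, the same argument provides $\sigma'$, after adjusting $\eps$ and $r_0$.

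If $u'$ is a partner of $u$, then two applications of Lemma~\ref{layers}(4) give $a(\sigma u)\ge\ip{\sigma u}{\sigma u'}\ge a(u)-6$. Likewise $a(\sigma'v)\ge a(v)-6$. So the increasing rearrangements of the two lists of numbers differ by at most $6$ in each place.
\end{proof}

\medskip\noindent\textbf{Construction of the charts.}
Let $m'=22m+17$. For $j\ge0$, put
\[
\Omega_j=\{A:r(A)>r_0,\ d(j,T(A))\le m'\},\qquad\Omega'_j=\{A\in\Omega_j:d(j,T(A))\ge5\}.
\]
Define a $1$--Lipschitz \emph{weight} by
\[
w_j(A)=\min\{\eps r(A),\,D_Z(A,W\smallsetminus\Omega_j)\},
\]
and define $w'_j$ in the same way from $\Omega'_j$. By Lemma~\ref{matching}, if $r(A)>2r_0$ then
\begin{equation}\label{weights}
\begin{aligned}
w_j(A)&=\eps r(A)&&\text{when }d(j,T(A))\le m'-6,\\
w'_j(A)&=\eps r(A)&&\text{when }11\le d(j,T(A))\le m'-6.
\end{aligned}
\end{equation}
To each weight we attach a family of forms, and we call the result a \emph{chart}.

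The $j^{\mathrm{th}}$ \emph{layer chart} has domain $\Omega_j$ and weight $w_j$. Let $A^j$ be the concatenation of the tuples $u^j$, for $u\in A$. By induction on $k$, the space $S_{k-1}(Z_j,R')^{2^nm}$ is separated by dominated forms. The forms of the chart are their pullbacks under $A\mapsto A^j$. By Lemma~\ref{layers}(2), they are Lipschitz and dominated modulo $Z$.

The $j^{\mathrm{th}}$ \emph{tip chart} has domain $\Omega'_j$ and weight $w'_j$. Call an entry $u$ of $A\in\Omega'_j$ \emph{isolated} if $a(u)<j$. Thus $a(u)\le j-5$ for isolated entries, and $a(u)\ge j+5$ for the others. Let $A_j$ be obtained from $A$ by replacing every non-isolated entry by $o$.

By \eqref{mono}, we have $S\subset S_k(Z_j,R'')$ for a constant $R''$. By the case $m=1$, the latter space is separated by forms $\eta$ that are dominated modulo $Z_j$. Apply Lemma~\ref{sym} to each $\eta$. The forms of the chart are the pullbacks of the resulting forms under $A\mapsto A_j$. They are dominated modulo $Z$.

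\begin{lemma}\label{tips}
Let $A,B\in\Omega'_j$.
\begin{enumerate}
\item If $D_Z(A,B)\le\eps r(A)$, then $\Delta_\eta(A_j,B_j)\lesssim D_Z(A,B)$ for every $\eta$.
\item If $u\in A$ is isolated, then $e_{Z_j}(u,B)\lesssim\max_\eta\Delta_\eta(A_j,B_j)$ and $|u|_{Z_j}\lesssim\max_\eta\Delta_\eta(A_j,\mathbf o)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that $u\in A$ and $v\in B$ are \emph{linked} if $\ip uv>j$. If two distinct entries $u,u'$ of one tuple are linked to the same entry of the other, then $\ip u{u'}\ge j-1$, so neither is isolated.

(1) We claim that an isolated entry $u\in A$ cannot be linked to a non-isolated entry $v\in B$. Indeed, let $v'$ be a partner of $v$. Lemma~\ref{matching} gives $\ip v{\sigma'v}\ge j+3$ and $\ip v{\sigma'v'}\ge j+1$. So $v$ is linked to two distinct entries of $A$, and hence to no isolated one. The same holds with $A$ and $B$ exchanged.

Thus each isolated entry is linked to at most one entry of the other tuple, and that entry is isolated. For an unlinked pair, $\HS(u)\cap\HS(v)\subset\HS(Z_j)$. It follows that $D_{Z_j}(u,v)\lesssim D_Z(A,B)$ when $u$ and $v$ are isolated and linked, and that $|u|_{Z_j}\lesssim D_Z(A,B)$ when $u$ is isolated and linked to nothing. Match the linked pairs with each other, and the remaining entries of $A_j$ and $B_j$ arbitrarily.

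(2) By domination, $\eta$ is bounded on unlinked pairs and on pairs involving $o$. Let $v$ be the isolated entry of $B$ linked to $u$, if there is one, and otherwise let $v=o$.

Consider an optimal matching for $\eta$. If it does not pair $u$ with $v$, then both $\eta(u,u)$ and $\eta(v,v)$ are $\lesssim\Delta_\eta(A_j,B_j)$. In either case, $d_\eta(u,v)\lesssim\Delta_\eta(A_j,B_j)$. Since the $\eta$ separate, the first inequality follows. The second is proved in the same way.
\end{proof}

By Lemma~\ref{tips}(1), Lemma~\ref{localise} applies to every form of every chart, with the weight of that chart. Each tuple lies in at most $m(2m'+1)$ of the sets $\Omega_j$. We may therefore apply Corollary~\ref{sparse} to the localised forms as $j$ varies, once for each type of chart, position in its family, and colour.

This produces dominated Lipschitz forms on $W$, whose number is bounded in terms of $n$, $k$ and $m$. For any pair of tuples, the largest distance given by a localised form is $\lesssim$ the largest distance given by these new forms. It remains to show that the localised forms handle the pairs not covered by Lemma~\ref{near}.

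\begin{lemma}\label{detect}
Suppose that $r(A)\ge\rho$ and $e_Z(A,B)\ge\rho$, with $\rho$ sufficiently large. Then there is a chart, of weight $\eps r(A)$ at $A$, with the following properties.
\begin{enumerate}
\item One of its forms $\beta$ has $\rho\lesssim\beta(A,A)$.
\item If $B$ lies in its domain, then one of its forms $\beta$ has $\rho\lesssim d_\beta(A,B)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $u\in A$ with $e_Z(u,B)\ge\rho$, and let $a=a(u)$. Since $|T(A)|\le m$, there is an integer $b\in[a+11,a+11+22m]$ with $d(b,T(A))\ge11$. We claim that
\[
\min\{r(A),e_Z(u,B)\}\ \lesssim\ e_{Z_b}(u,B)+\sum_{(a-3)_+\le j<b}e_{Z_j}(A^j,B^j).
\]
Consider a limit in which the right side is negligible but $r(A)$ is not. By Lemma~\ref{layers}(2),
\[
\HS(u)\smallsetminus\HS(Z_{a-3})\subset\HS(B).
\]
By \eqref{private}, some $\hs\in\HS_Z(u)$ is not in $\HS(A\smallsetminus u)$. By Lemma~\ref{layers}(3), applied to $u$ and a partner, $\hs$ misses $Z_{a-2}$. So $\hs\in\HS(v)$ for some $v\in B$, and this forces $\ip uv\ge a-1$. Lemma~\ref{layers}(3) now gives $\HS_Z(u)\cap\HS(Z_{a-3})\subset\HS(v)$. Hence $e_Z(u,B)$ is negligible, proving the claim.

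The right side has boundedly many terms, so $\rho\lesssim s$ for one of these terms $s$. If $s=e_{Z_j}(A^j,B^j)$, take the $j^{\mathrm{th}}$ layer chart, and note that $s\lesssim D_{Z_j}(A^j,\mathbf o)$ as well. If $s=e_{Z_b}(u,B)$, take the $b^{\mathrm{th}}$ tip chart, in which $u$ is isolated, and use Lemma~\ref{tips}(2).

In either case (2) holds, and some form of the chart puts the image of $A$ at distance at least comparable to $\rho$ from $\mathbf o$. By domination, the height of $\mathbf o$ is bounded, so (1) holds too. The weight is given by \eqref{weights}.
\end{proof}

We can now finish the proof of Proposition~\ref{induction}, and with it that of Theorem~\ref{main}. Let $A,B\in W$, and assume that $D=D_Z(A,B)$ is large. By Lemma~\ref{near} and symmetry, we may assume that $r(A)>\delta D$ and $r(A)\ge r(B)$.

Suppose first that $r(B)<r(A)/8$. Since $r(A)\lesssim e_Z(A,\mathbf o)$, we can apply Lemma~\ref{detect} to $A$ and $\mathbf o$, with $\rho$ comparable to $r(A)$. The resulting chart has weight $\eps r(A)$ at $A$, and weight less than $\eps r(A)/8$ at $B$. By Lemma~\ref{detect}(1) and the second case of Lemma~\ref{localise}, some localised form has $D\lesssim d_{\beta'}(A,B)$.

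Otherwise $D\lesssim r(A)$ and $D\lesssim r(B)$. After exchanging $A$ and $B$ if necessary, we also have $D\lesssim e_Z(A,B)$. Apply Lemma~\ref{detect} with $\rho$ comparable to $D$. If the weights of the chart at $A$ and $B$ are within a factor of $8$, use part (2) and the first case of Lemma~\ref{localise}. If they are not, use part (1) and the second case. Again, some localised form has $D\lesssim d_{\beta'}(A,B)$. \qed

\section{Applications}\label{applications}

We give CAT(0) cube complexes their $\ell^1$ metric. An $n$--dimensional one is then a geodesic median space of rank $n$.

\begin{corollary}\label{trees}
Every asymptotic cone of a geodesic coarse median space of rank at most $n$, and every geodesic median space of rank at most $n$, admits a bilipschitz embedding in a product of $N(n)$ real trees. Every $n$--dimensional CAT(0) cube complex quasiisometrically embeds in a product of $N(n)$ simplicial trees.
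\end{corollary}

\begin{proof}
Quasiisometric embeddings induce bilipschitz embeddings of asymptotic cones, and the cones of a geodesic hyperbolic space are $\R$--trees. This proves the first statement.

Let $(Q,d)$ be a geodesic median space of rank at most $n$. Let $X$ be the wedge, at a basepoint, of the rescaled spaces $(Q,id)$ for $i\in\mathbf N$. This is again a geodesic median space of rank at most $n$. It is coarse median because finitely generated median algebras are finite. Since $Q$ embeds isometrically in the cone of $X$ at scales $i$, the first statement applies. Finally, every $\R$--tree is quasiisometric to a simplicial tree.
\end{proof}

\begin{remark}\label{notqm}
The embedding in Theorem~\ref{main} cannot in general be quasimedian; a similar observation is made in \cite{DP}. Let $Q$ be a finite-dimensional CAT(0) cube complex whose crossing graph has infinite chromatic number \cite{CH,DP}, and form $X$ as above. A quasimedian quasiisometric embedding of $X$ in a finite product of hyperbolic spaces would induce an injective median morphism from $Q$ to a finite product of $\R$--trees. Colour each hyperplane by a factor in which its dual edges are not collapsed. A tree contains no median square, so crossing hyperplanes would receive different colours, a contradiction.
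\end{remark}

Recall that a space has finite \emph{asymptotic Assouad--Nagata dimension} if there are numbers $N$ and $C$ such that, for all large $r$, it is covered by $N$ families of $r$--separated sets of diameter at most $Cr$. This implies finite asymptotic dimension. The colouring argument in the next proof is due to Papasoglu \cite{Pap}.

\begin{proposition}\label{nagata}
If a connected graph $\Gamma$ of bounded degree quasiisometrically embeds in a finite product of geodesic hyperbolic spaces, then it has finite asymptotic Assouad--Nagata dimension.
\end{proposition}

\begin{proof}
Let $F_1,\dots,F_N$ be the coordinates of the embedding. Let $h(x)\in\R^N$ record the distances from the points $F_i(x)$ to chosen basepoints. Fix $c>0$ such that, for large $r$, vertices at distance at most $cr$ have $h$--values at distance less than $r$.

Let $r$ be a large integer. Tile $\R^N$ by half-open cubes of side $r$, and colour them with $2^N$ colours so that distinct cubes of the same colour are $r$--separated. For a cube $B$, let $\Gamma_B$ be the graph on $h^{-1}(B)$ in which vertices are adjacent when their distance in $\Gamma$ is at most $cr$.

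Put $T=2^r$. Along a path of length $2T$ in $\Gamma_B$, hyperbolicity loses only $O(r)$ in each Gromov product. All heights lie in $B$, so the endpoints are $O(r)$--close in every factor. Hence every $T$--ball of $\Gamma_B$ has diameter $O(r)$ in $\Gamma$. It therefore has at most $T^s$ vertices, for an integer $s$ independent of $r$.

It suffices to colour $\Gamma_B$ with $s+1$ colours so that every monochromatic component has diameter $O(r)$ in $\Gamma$. By compactness, it is enough to colour an arbitrary finite subset $V_0$. Given $V_q$, choose $V_{q+1}\subset V_q$ of least cardinality such that each component of $V_q\smallsetminus V_{q+1}$ lies in a $T$--ball of $\Gamma_B$.

Write $B(x,t)$ and $S(x,t)$ for the balls and spheres of $\Gamma_B$. For $t\le T$, replacing $V_{q+1}\cap B(x,t)$ by $V_q\cap S(x,t)$ preserves the condition on components. So $|V_{q+1}\cap B(x,t)|\le|V_q\cap S(x,t)|$. Averaging over $T/2^{q+1}<t\le T/2^q$ gives
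\[
\big|V_{q+1}\cap B(x,T/2^{q+1})\big|\le\frac{2^{q+1}}T\,\big|V_q\cap B(x,T/2^q)\big|.
\]
For large $r$, it follows that $V_{s+1}$ is empty. The sets $V_q\smallsetminus V_{q+1}$, for $0\le q\le s$, are the required colour classes.
\end{proof}

Combining this with Theorem~\ref{main} gives our final result.

\begin{corollary}\label{asdim}
Every connected graph of bounded degree that has a coarse median of finite rank has finite asymptotic Assouad--Nagata dimension. In particular, every finitely generated coarse median group of finite rank has finite asymptotic dimension.
\end{corollary}

\end{document}
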